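\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Cplx}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\xX}{\mathbf{x}}
\newcommand{\nN}{\mathbf{n}}
\newcommand{\cC}{\mathbf{c}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\II}{\mathcal{I}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}

\title[Uniqueness of tangent flows at all singular times]{Uniqueness of tangent flows at all singular times in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a mean curvature flow of embedded surfaces in $\Real^3$, continued through its singularities, has a unique backward tangent flow at every point and every time. No assumption is made on the type of the singularity, and the convergence has a rate. We also show that blow-up limits have unique tangent flows at infinity, and that the Gaussian area is locally constant on the space of self-shrinkers near any singularity model.
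\end{abstract}
\maketitle

\section{Introduction}
A family of surfaces in $\Real^3$ moves by \emph{mean curvature} if
\[
\frac{d\xX}{dt}=\mathbf H .
\]
A closed surface becomes singular in finite time, after which the motion continues as a Brakke flow \cite{Brakke}. By Huisken's monotonicity formula \cite{Huisken}, parabolic dilations about a point of space-time subconverge to \emph{tangent flows}, which shrink self-similarly for $t<0$ -- see \cite{I}. The uniqueness problem asks whether the limit is independent of the subsequence.

We solve this problem for the almost regular flows of Bamler-Kleiner \cite{BK}. These include the innermost and outermost flows of every closed embedded surface, and hence every non-fattening level set flow of such a surface.

\begin{thm}\label{thm:main}
Let $\mathcal M$ be a bounded almost regular mean curvature flow in $\Real^3$, and let $(\xX_0,T)$ be any point of $\mathcal M$ after the initial time. There is a smooth properly embedded self-shrinker $\Sigma$ so that every tangent flow at $(\xX_0,T)$ equals $[\sqrt{-t}\,\Sigma]$ for all $t<0$. Likewise, every blow-up limit of $\mathcal M$ has a unique tangent flow at infinity.
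\end{thm}

Say that a smooth properly embedded self-shrinker has \emph{standard ends} if it has finitely many ends, each smoothly asymptotic to a regular cone or to a round cylinder of radius $\sqrt2$, and the links of the cones and the directions of the cylinders are pairwise disjoint in $\mathbb S^2$. By \cite[Theorems 1.2 and 1.10]{BK}, which build on work of Wang \cite{Wang}, every self-shrinker arising as a blow-up limit of $\mathcal M$ is smooth, has multiplicity one and has standard ends. A tangent flow at infinity of a blow-up limit is again a blow-up limit. Thus Theorem \ref{thm:main} follows from the next result, whose notation is explained in Section \ref{sec:not}.

\begin{thm}\label{thm:general}
Let $\Sigma$ have standard ends and let $\mu_t$ be a unit-regular integral Brakke flow in $\Real^3$ with bounded area ratios. If one tangent flow at $(\xX_0,T)$ is $[\sqrt{-t}\,\Sigma]$ for $t<0$, then the rescaled flow $N_s$ converges to $\Sigma$ smoothly on compact sets, and
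\[
d_V(N_s,[\Sigma])=O(s^{-\beta})\quad\text{for some }\beta>0 .
\]
If $\mu_t$ is ancient and one tangent flow at infinity is $[\sqrt{-t}\,\Sigma]$, then $N_s\to[\Sigma]$ as $s\to-\infty$.
\end{thm}

The proof also gives a rigidity property of self-shrinkers.

\begin{cor}\label{cor:rigid}
Let $\Sigma$ have standard ends and let $\Sigma_i$ be smooth properly embedded self-shrinkers with uniformly bounded area ratios and $[\Sigma_i]\to[\Sigma]$. For large $i$, $\FF[\Sigma_i]=\FF[\Sigma]$. If $\Sigma$ has a cylindrical end, then, for large $i$, $\Sigma_i$ is not asymptotically conical.
\end{cor}

At the first singular time, Bernstein-Wang \cite{BW} used \cite{I} and \cite{CIM} to prove uniqueness up to rotation for multiples of planes, cylinders and spheres. With multiplicity one, uniqueness is due to Schulze \cite{Schulze} for closed shrinkers, to Colding-Minicozzi \cite{CM} for cylinders and to Chodosh-Schulze \cite{CS} for asymptotically conical shrinkers. These three works use gradient inequalities, following Simon \cite{Simon}. The closest result to ours is a recent preprint of OpenAI \cite{OA}, which proves uniqueness for all models at the \emph{first} singular time of a smooth closed embedded flow. Flows through singularities are explicitly left aside there.

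The plan of Sections \ref{sec:ends}--\ref{sec:rigid} is the one introduced in \cite{OA}. One reduces the Gaussian area to a formal series, uses complex contours and a Stokes constant of the translator equation to show that no formal curve of critical points opens a cylindrical end, and applies the real Nullstellensatz. In particular, Proposition \ref{prop:formal} is a form of the central assertion of \cite{OA}. The generic angle in its proof, and the choice of a radius from earlier energy drops, also appear there. We give full proofs, based on a free boundary problem at a complex height, and use no result of \cite{OA}. The main new statement is Proposition \ref{prop:unique}. It is a stability theorem for weak flows that is uniform in the length of the time interval and allows the Gaussian area to lie on either side of $\FF[\Sigma]$.

As in the works above, we treat only the negative times of a tangent flow. We do not decide Ilmanen's conjecture that the cylinder is the only self-shrinker with a cylindrical end.

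\section{Notation}\label{sec:not}
Let $\Phi=e^{-|\xX|^2/4}$ and $\FF[\mu]=\int\Phi\,d\mu$, and let $[S]$ be the area measure of a surface $S$. Write $\mathbf H=-H\nN$ and $\phi=-H+\frac12\xX\cdot\nN$. Self-shrinkers are the solutions of $\phi=0$, and the linearization of $\phi$ is
\[
L_S=\Delta_S-\tfrac12\xX\cdot\nabla_S+|A|^2+\tfrac12 .
\]
The norms $\|\cdot\|=\|\cdot\|_{L^2}$ and $\|\cdot\|_{H^k}$ are weighted by $\Phi$. We write $\lesssim$ for inequality up to a constant, and $c$ for small positive constants. If $A$ and $\phi$ are bounded on $S$, then the divergence theorem applied to $w^2\Phi\,\xX^\top$ and the Bochner formula give, for compactly supported $w$,
\begin{equation}\label{eq:gauss}
\||\xX|w\|\lesssim\|w\|_{H^1},\qquad \|w\|_{H^2}+\||\xX|\nabla w\|\lesssim\|L_Sw\|+\|w\| .
\end{equation}

On measures with \emph{area ratios} $\mu(B_r(\xX))/r^2\le C_0$, weak convergence is metrized by
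\[
d_V(\mu_1,\mu_2)=\sup\Big\{\int f\Phi\,d\mu_1-\int f\Phi\,d\mu_2:\ \|f\|_{C^1}\le1\Big\}.
\]
The \emph{rescaled flow} $N_s$ is obtained from $\mu_{T-e^{-s}}$ by translating $\xX_0$ to the origin and dilating by $e^{s/2}$. Brakke's inequality, tested with $(1\pm f)\Phi$, gives for $s\le s'\le s+2$
\begin{equation}\label{eq:mono}
\int_s^{s'}\!\!\int\phi^2\Phi\,dN\,ds+c\,d_V(N_s,N_{s'})^2\le2\big(\FF[N_s]-\FF[N_{s'}]\big).
\end{equation}
A Brakke flow is \emph{unit-regular} if it is smooth near each point of density one. Limits of such flows are unit-regular, and the convergence is smooth wherever the limit is smooth with multiplicity one \cite{White,SW}.

\section{Cylindrical Ends}\label{sec:ends}
The radial graph $(r\cos\theta,r\sin\theta,z)$ is a self-shrinker if and only if
\begin{equation}\label{eq:graph}
\frac{(1+\frac{r_\theta^2}{r^2})r_{zz}+(1+r_z^2)\frac{r_{\theta\theta}}{r^2}-\frac{2r_zr_\theta r_{z\theta}}{r^2}-\frac{r_\theta^2}{r^3}}{1+r_z^2+r_\theta^2/r^2}-\frac1r+\frac{r-zr_z}2=0 .
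\end{equation}
We solve this equation for complex $r$, with $z$ running along a contour $\Gamma$ from a real point $z_0$ to a complex point $Z$. Derivatives in $z$ are taken along $\Gamma$, and geometric quantities are defined by their usual algebraic formulas. The solutions will be close to $\sqrt{2+\alpha z^2}$, so we set
\[
Y=\alpha+2z^{-2},\qquad U=z^2Y,\qquad\tau=-\log Y,\qquad P=|z^4Y|^{1/2},\qquad Y_Z=Y(Z).
\]
Thus $d\tau=4\,dz/(zU)$ and $|z\,dz|=P^2|d\tau|/4$. Fix large constants $z_0$ and $\Lambda$. Call $(\alpha,Z)$ \emph{admissible} if $|Z|$ is sufficiently large and
\[
|\arg Z|\le\tfrac1{100},\qquad|\alpha Z^2|\le4,\qquad|\arg Y_Z|\le0.6\pi,\qquad|Z^4Y_Z|\ge\Lambda .
\]
To define $\Gamma$, trace $2z^{-2}$ backward from $2Z^{-2}$. First go a distance $50|Z|^{-2}$ in the direction of argument $\frac15\arg Y_Z$. Then turn smoothly, with slope at most $0.4$, to join the positive axis before $500|Z|^{-2}$, and follow that axis. In this way $\Gamma$ contains $[z_0,|Z|/20]$, $|z|$ is comparable to $|Z|$ on the rest of $\Gamma$, and
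\begin{equation}\label{eq:angles}
|\arg(z\,dz)|\le0.49\pi,\qquad|\arg d\tau|\le0.49\pi,\qquad P^2\ge c\min\{\Lambda,z_0^2\}.
\end{equation}

Let $R(z)$ be the rotationally symmetric solution of \eqref{eq:graph} with $R(Z)=\sqrt{U(Z)}$ and $R_z(Z)=0$. Put
\[
\beta=\frac{R^2-2}{z^2},\quad g=zRR_z-R^2+2,\quad \II=\beta\Big(1+\frac2{z^2}\Big)-\beta^2\log\frac{R^2}{z^2},\quad\sigma=\int_z^Z|z\,dz| .
\]

\begin{lem}\label{lem:ode}
The solution $R$ exists along $\Gamma$, and
\begin{equation}\label{eq:ode}
\begin{gathered}
g=4\beta R^{-2}+O\big(|\alpha z^2|(P^{-4}+e^{-c\sigma})\big),\\
|\beta-\alpha|\lesssim|Z|^{-2}|Y|+|Z|^{-4}(1+\log|Y/Y_Z|).
\end{gathered}
\end{equation}
In particular, $|g|\lesssim1$, $|R_z|\lesssim P^{-1}$ and $|R^2/U-1|\lesssim\Lambda^{-1}+|Z|^{-2}$. Where $|z|$ is comparable to $|Z|$,
\begin{equation}\label{eq:inv}
|d\II|\lesssim|Z|^{-4}\big((P^{-2}+|Z|^{-2}\log|Z|)\,|d\tau|+e^{-c\sigma}|d\sigma|\big).
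\end{equation}
\end{lem}
\begin{proof}
The equation is $2RR_{zz}=(1+R_z^2)g$, which is equivalent to
\[
\beta_z=\frac{2g}{z^3},\qquad g_z=\frac z2(1+R_z^2)g+\frac{(g+\beta z^2)(g-2)}{zR^2},\qquad R_z=\frac{g+\beta z^2}{zR},
\]
with $\beta(Z)=\alpha$ and $g(Z)=-\alpha Z^2$. Integrate backward from $Z$ for as long as $|g|$ is below a large constant, $|\beta|\le2|\alpha|$ and $|R^2/U-1|\le\frac12$. Then $\tilde g=g-4\beta R^{-2}$ satisfies
\[
\tilde g_z=\tfrac z2\big(\tilde g+O(P^{-2}|\tilde g|+|\alpha z^2|P^{-4})\big).
\]
By \eqref{eq:angles}, this equation contracts at a definite rate in $\sigma$, while $\log P$ and $\log|z|$ vary slowly in $\sigma$. This gives the estimate for $g$. Hence $|\beta-\alpha|\lesssim|\alpha|(|Z|^{-2}+\int_z^Z|z|^{-2}|d\tau|)$. As $|z|^{-2}\lesssim|Y|+|\alpha|$, the estimate for $\beta$ follows. These estimates improve the three assumed bounds, so they hold on all of $\Gamma$. Finally, \eqref{eq:inv} follows from
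\[
d\II=2\tilde gz^{-3}dz+\big(2z^{-2}-2\beta\log(R^2/z^2)-\beta^2z^2R^{-2}\big)d\beta .\qedhere
\]
\end{proof}

We call $a=\II(|Z|/20)$ the \emph{opening} of $R$. Set
\[
T(a,Z)=\frac{Z^4}8\big(a+2Z^{-2}-4a^2\log Z\big),\qquad y_0=\frac{Z^4Y_Z}8=\frac{Z^2R(Z)^2}8 .
\]
By \eqref{eq:inv}, $a=\alpha-\alpha^2\log Y_Z+O(|Z|^{-4})$. Therefore
\begin{equation}\label{eq:T}
a=\alpha+O(|Z|^{-4}\log|Z|),\qquad T(a,Z)=y_0+O(\log|y_0|).
\end{equation}

If $y_0$ stays bounded as $|Z|\to\infty$, then $y=Z^2R^2/8$, as a function of $t=(Z^2-z^2)/4$, converges locally uniformly to the solution of
\begin{equation}\label{eq:trans}
y''=1-y'+\frac{y'^2(2-y')}{2y},\qquad y(0)=y_0,\quad y'(0)=0 .
\end{equation}
Here $\rho=\sqrt{2y}$ is the radius of a rotationally symmetric translator with a neck at $t=0$. Consider paths in $t$ with $|\arg dt|\le0.46\pi$ on which $|y_0+t|$ stays large. Along them, variation of constants gives $y'=1+\frac1{2y}+O(|y|^{-2}+e^{-c|t|})$. Hence $y-t-\frac12\log(8y)-\frac12$ has uniformly bounded variation. It has a limit $\TT(y_0)=y_0-\frac12\log y_0+O(1)$, which is holomorphic in $y_0$ and does not depend on the direction of the path.

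\begin{lem}\label{lem:stokes}
As $|Z|\to\infty$, $T(a,Z)\to\TT(y_0)$ locally uniformly in $y_0$. If $\gamma$ is the boundary of $\{|y_0|>\Lambda_1,\ |\arg y_0|<0.55\pi\}$, with $\Lambda_1$ large, then
\[
I=\int_\gamma\sqrt{2y_0}\;e^{\TT}\,d\TT\ne0 .
\]
\end{lem}
\begin{proof}
For fixed $t$, substitution gives $T(\II,Z)=y-t-\frac12\log(8y)-\frac12+o(1)$. By \eqref{eq:inv}, $T(\II,Z)-T(a,Z)=O(|y|^{-1})+o(1)$. Letting $t\to\infty$ proves the first claim.

As a function of $y$, the quantity $h=1-1/y'$ solves
\begin{equation}\label{eq:h}
h_y=-h(1-h)^2+\frac{1-2h}{2y}.
\end{equation}
Small solutions approach each other exponentially along lines on which $\re y$ increases. Integrating from infinity along the half-lines $y+e^{\pm0.55\pi i}[0,\infty)$ gives holomorphic solutions $h^\pm=O(|y|^{-1})$, defined for large $y$ in the closed upper and lower half-planes. By the contraction property, they agree on the negative axis.

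If they also agreed on the positive axis, then \eqref{eq:h} would have a convergent solution $h=\sum_{j\ge1}h_jy^{-j}$. However, \eqref{eq:h} reads
\[
h=y^{-1}(1-h)^{-2}\Big(\tfrac12+\sum_j(j-1)h_jy^{-j}\Big),
\]
so all $h_j>0$ and $h_{j+1}\ge(j-1)h_j$. Thus $h^+\neq h^-$ on the positive axis. Their difference solves a linear equation with coefficient $-1+y^{-1}+O(y^{-2})$, so it is asymptotic to a nonzero multiple of $ye^{-y}$. Let $\mathcal E=\rho(1+\rho_t^2)^{-1/2}$, regarded as a function of $y$ and $h$. As $\mathcal E_h\sim-(2y)^{-1/2}$,
\begin{equation}\label{eq:Ediff}
\lim_{y\to+\infty}y^{-1/2}e^y\big(\mathcal E(y,h^+)-\mathcal E(y,h^-)\big)\ne0 .
\end{equation}

Now fix a large real $y_1$. For $y_0\in\gamma$, follow \eqref{eq:trans} along a fixed real interval until $h$ is small, and then along a segment in the $y$-plane to $y_1$. Let $t_1$ and $\mathcal E_1$ be the final values of $t$ and $\mathcal E$. At the two ends of $\gamma$, $\mathcal E_1$ tends to $\mathcal E(y_1,h^\pm)$.

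Equation \eqref{eq:trans} is the Euler-Lagrange equation of $e^t\rho(1+\rho_t^2)^{1/2}$, and along solutions this Lagrangian equals $(e^t\mathcal E)_t$. So the action is $e^{t_1}\mathcal E_1-\sqrt{2y_0}$. By the first variation formula and $\rho_t(0)=0$, the differential of the action is $e^{t_1}\mathcal E_1\,dt_1$. Hence $d\mathcal E_1=e^{-t_1}d\sqrt{2y_0}$. Moreover, $t_1-y_1+\frac12\log(8y_1)+\frac12+\TT(y_0)$ is uniformly bounded and tends to zero as $y_1\to\infty$. By dominated convergence, \eqref{eq:Ediff} is a nonzero multiple of $\int_\gamma e^\TT d\sqrt{2y_0}=-I$.
\end{proof}

We turn to solutions without symmetry. Call a Fourier mode $v_k(z)e^{ik\theta}$ \emph{low} if $|k|\le1$ and \emph{high} otherwise. Given positive weights $W_{\rm lo},W_{\rm hi}$ on $\Gamma$, let $W_k$ be the one that corresponds to $k$. With $\langle k\rangle=1+|k|$, set
\begin{align*}
\|f\|_W&=\sum_k\langle k\rangle\sup_\Gamma\frac{|f_k|}{W_k},\\
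\|v\|_{2,W}&=\sum_k\langle k\rangle\sup_\Gamma\frac{\langle k\rangle^2|v_k|+(|zU|+|k||U|^{1/2})|v_k'|+|Uv_k''|}{W_k}.
\end{align*}

\begin{lem}\label{lem:lin}
Suppose that the derivatives of $\log W_{\rm lo}$ and $\log W_{\rm hi}$ with respect to $\re\tau$ lie in $[-2,0.45]$ and $[-0.9,2]$, respectively. Prescribe the high modes of $v$ at $z_0$, and prescribe $v_z$ and the low modes of $v$ at $Z$. Then
\[
\mathcal Av:=U\big(v_{zz}-\tfrac z2v_z\big)+v_{\theta\theta}+2v=f
\]
has a unique solution. The norm $\|v\|_{2,W}$ is at most an absolute constant times the sum of $\|f\|_W$ and the contributions of the boundary data to $\|\cdot\|_{2,W}$. The same holds on $[z_0,z_1]$ for $2z_0\le z_1\le|Z|/20$.
\end{lem}
\begin{proof}
Fix $k$ and let $m=2-k^2$ and $D=(1-16m/(z^2U))^{1/2}$. The characteristic roots $\lambda_\pm=\frac z4(1\pm D)$ satisfy
\[
\lambda_+dz=\frac{1+D}4\,z\,dz,\qquad\lambda_-dz=\frac m{1+D}\,d\tau,\qquad U\lambda_+\lambda_-=m .
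\]
For high modes, $\arg(1+D)$ lies between $0$ and $\frac12(\arg d\tau-\arg(z\,dz))$. So, by \eqref{eq:angles}, both $\lambda_+dz$ and $-\lambda_-dz$ have argument at most $0.49\pi$ in absolute value. For bounded $k$ we have $D=1+O(P^{-2})$, and for large $k$ the ratio $|m/(1+D)|$ is large. In all cases $|U\lambda_+|$ is comparable to $|zU|+|k||U|^{1/2}$.

Write $v_k=p_++p_-$ and $v_k'=\lambda_+p_++\lambda_-p_-$, and put $V_+=U\lambda_+^2p_+$ and $V_-=mp_-$. The logarithmic derivatives of $U$ and $\lambda_\pm$ are $O(|zU|^{-1})$, so
\[
V_\pm'=\lambda_\pm\big(V_\pm+O(|f_k|)+O(P^{-2})(|V_+|+|V_-|)\big).
\]
Integrate $V_+$ backward; its rate in $\re\tau$ is at least $cP^2$. For low modes, integrate $V_-$ backward; its rate is close to $1$ or $\frac12$. For high modes, integrate $V_-$ forward; its rate is below $-0.99$. By the hypothesis on the weights, each integration is bounded in the weighted supremum norm, uniformly in $k$. The $O(P^{-2})$ terms can therefore be absorbed.

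For high modes the boundary conditions are $V_++V_-=U\lambda_+v_k'$ at $Z$ and $V_-+(\lambda_-/\lambda_+)V_+=mv_k$ at $z_0$. We have $|\lambda_-/\lambda_+|\le1$, and $V_+$ is strongly damped between $Z$ and $z_0$, so this coupling is absorbed as well. Finally, $V_\pm$ and the equation control all terms of the norm.
\end{proof}

Let $\omega=|Y/Y(z_0)|$. It is comparable to $(z_0/z)^2$ on the real part of $\Gamma$.

\begin{prop}\label{prop:end}
There is an absolute constant $\kappa>0$ with the following property. Let $(\alpha,Z)$ be admissible, and let $q(\theta)$ have only high modes, with $\sum|k|^3|q_k|<\kappa$. Then \eqref{eq:graph} has a solution $r=R(1+v)$ with high modes $q$ at $z_0$, with $r_z=0$ at $Z$, and with $v$ and $v_\theta$ of size $O(\kappa\omega^{0.9})$. Moreover:
\begin{enumerate}
\item The values of $r$ on $[z_0,z_0+2]$ and at $Z$ are holomorphic in $(\alpha,Z,q)$.
\item There are functions $r^0,r^1,r^2$ on $[z_0,\infty)\times\mathbb S^1$, holomorphic in $q$, so that for bounded $z$, in the norm $\sum\langle k\rangle^3|r_k|$,
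\[
r=r^0+ar^1+a^2r^2+O(|Z|^{-4.5}).
\]
The function $r^0$ is bounded, and $r^1=z^2/\sqrt8+O(z^{0.2})$.
\item A self-shrinking end asymptotic to the cylinder $r=\sqrt2$ is, if $z_0$ is large, the graph of $r^0$ for some $q$. This $q$ tends to $0$ as $z_0\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Substitute $r=R(1+v)$ in \eqref{eq:graph} and multiply by $R$. Using $2RR_{zz}=(1+R_z^2)g$, the equation becomes
\[
\mathcal Av=\mathcal Bv+Q(v).
\]
Here $\mathcal B$ is linear, preserves each mode, and by Lemma \ref{lem:ode} has norm $O(\sup P^{-1}+\sup|R^2/U-1|)$. The term $Q$ is a power series in $v,v_\theta,v_{\theta\theta},Rv_z,Rv_{z\theta},R^2v_{zz}$. It begins with quadratic terms and converges uniformly on a fixed polydisc.

Take $W_{\rm hi}=\omega^{0.9}$ and $W_{\rm lo}=\omega^{1.8}$, and require that $v_z$ and the low modes of $v$ vanish at $Z$. The norm $\|\cdot\|_1$ is an algebra norm, so $Q(v)$ is controlled with weight $\omega^{1.8}$. Lemma \ref{lem:lin} and the contraction principle give a solution with $\|v\|_{2,W}\lesssim\kappa$, holomorphic in $\alpha$ and $q$.

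(1) If the parametrized contour is replaced by $z+\epsilon\chi$, the solution is holomorphic in $\epsilon$. If $\chi$ vanishes at both ends, then $\partial_\epsilon v-\chi v_z$ solves the homogeneous linearized problem. It is therefore zero; here we use Lemma \ref{lem:lin} without the outer factor $\langle k\rangle$, which its proof allows. So $r$ is unchanged wherever $\chi=0$, and (1) follows.

(2) Let $r,\tilde r$ have the same $a$ and $q$ and comparable $|Z|,|\tilde Z|$. Let $z_1=\min\{|Z|,|\tilde Z|\}/20$. By \eqref{eq:inv}, the two values of $\beta$ at $z_1$ differ by $O(z_1^{-6}\log z_1)$. Then, by \eqref{eq:ode}, $R-\tilde R$ and $z(R-\tilde R)_z$ are $O(z_1^{-4}\log z_1)$ at $z_1$. On all of $[z_0,z_1]$, \eqref{eq:ode} and \eqref{eq:T} show that $\tilde R/R-1$ is $O(z_1^{-2}\log z_1)$ in $\|\cdot\|_{2,1}$. Thus $\tilde r/R-1$, like $v$, is $O(\kappa)$ in the norm with weight $\omega^{0.9}$.

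The difference $\delta=(r-\tilde r)/R$ solves $\mathcal A\delta=\mathcal B\delta+O(\kappa\omega^{0.9})\delta$. Its high modes vanish at $z_0$. With $\omega_1=\omega(z_1)$, its data at $z_1$ are $O(\omega_1^{1.8})$ in the low modes and $O(\omega_1^{0.9})$ in the high modes. Apply Lemma \ref{lem:lin} with
\[
W_{\rm lo}=\omega_1^{1.8}(\omega_1/\omega)^{0.45},\qquad W_{\rm hi}=W_{\rm lo}+\omega_1^{0.9}(\omega_1/\omega)^2 .
\]
As $\omega^{0.9}W_{\rm hi}\le2W_{\rm lo}$, the last term of the equation is absorbed, and
\begin{equation}\label{eq:compare}
|r-\tilde r|\lesssim z_1^{-4.5}z^{2.7}\qquad\text{on }[z_0,z_1].
\end{equation}

For $Z=Z_n=10^n$, \eqref{eq:T} shows that the solution $r_n$ is a holomorphic function of $a$ on $|a|\le\frac12Z_n^{-2}$. For fixed $z$, \eqref{eq:compare} and Cauchy's estimates bound the $i$-th Taylor coefficient of $r_{n+1}-r_n$ by $C(CZ_n^2)^iZ_n^{-4.5}$. So the coefficients with $i\le2$ converge, to limits $r^i$. Summing over later $n$ for $i\le2$, and over earlier $n$ for the Taylor remainder, proves the expansion for $r_n$ when $|a|\le cZ_n^{-2}$. One more use of \eqref{eq:compare} proves it in general. If $Z_n$ is a fixed large multiple of $z$, then $r_n=\sqrt{2+az^2}+O(z^{-1.8})$. Cauchy's estimate and \eqref{eq:compare} now give the bounds on $r^0$ and $r^1$.

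(3) Such an end has the form $\sqrt2(1+v)$, where $v$ and its derivatives tend to zero. By the equation, so does $zv_z$, and hence $\|v\|_{2,1}$ is small. Compare it on $[z_0,z_1]$ with the solution having $\alpha=0$ and the same $q$, using the weight $(\omega_1/\omega)^{0.45}$ for all modes. Then let $z_1\to\infty$.
\end{proof}

\section{A Finite Dimensional Reduction}\label{sec:red}
From now on $\Sigma$ has standard ends. The index $j$ runs over its cylindrical ends, if there are any. By \eqref{eq:gauss}, $L=L_\Sigma$ has discrete spectrum. So there are linearly independent $\psi_1,\dots,\psi_d\in C_c^\infty(\Sigma)$ such that $-L$ is coercive on the $H^1$ functions with
\[
\ell_i(u):=\int_\Sigma u\psi_i\Phi=0,\qquad1\le i\le d .
\]
In particular,
\begin{equation}\label{eq:inj}
w\in H^1,\quad Lw\in\operatorname{span}\{\psi_i\},\quad\ell(w)=0\quad\Longrightarrow\quad w=0 .
\end{equation}
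On each cylindrical end, the function $r^1$ of Proposition \ref{prop:end} gives a Jacobi field of quadratic growth. Cut it off to obtain a function $J_j$ on $\Sigma$, and enlarge the list $\{\psi_i\}$ so that its span contains each $LJ_j$. Then increase $z_0$ so that the $\psi_i$ vanish where $z\ge z_0-2$.

Let $\Sigma'$ be $\Sigma$ with the regions $z>z_0+1$ of the cylindrical ends removed. We deform $\Sigma'$ in two steps. First take the graph of a complex function $u$ along a transverse field that equals $\nN$ away from the regions $z>z_0-2$ and is radial where $z\ge z_0-1$. Then apply to end $j$ a small complex rotation $O_j$ tilting its axis, cut off to the identity between $z=z_0-1$ and $z=z_0-2$. Each $O_j$ has two parameters. Given $\ell\in\Cplx^d$, the rotations and boundary values $p$, we seek $u$ and $\cC\in\Cplx^d$ with
\begin{equation}\label{eq:core}
\delta\FF=\sum_i\cC_i\,\delta\ell_i(u)\ \text{ for compactly supported }\delta u,\qquad\ell(u)=\ell,\qquad u|_{\partial\Sigma'}=p .
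\end{equation}
Such a surface solves $\phi=0$ outside the supports of the $\psi_i$.

\begin{lem}\label{lem:core}
For small data, with $p\in C^{2,1/2}$, problem \eqref{eq:core} has a unique small solution. It is holomorphic in the data, and $|u|\lesssim1+|\xX|$.
\end{lem}
\begin{proof}
On compact sets we use the $C^{2,1/2}$ norm. On a conical end we use the parabolic $C^{2,1/2}$ norm of $u^\sharp(\xX,t)=\sqrt{-t}\,u(\xX/\sqrt{-t})$ on $\sqrt{-t}\,\Sigma\cap(B_2\setminus B_1)$, for $t<0$ near $0$; compare \cite{CS}. This flow is smooth up to $t=0$. The equation for $u$ is the graphical mean curvature flow equation for $u^\sharp$. It therefore defines a holomorphic map to the corresponding $C^{0,1/2}$ space, whose elements are $O(|\xX|^{-1})$.

By coercivity, the linearized problem has a unique $H^1$ solution. On a conical end, $L|\xX|=O(|\xX|^{-1})$ and $L|\xX|^{-1}=(1+o(1))|\xX|^{-1}$. So $|\xX|-C|\xX|^{-1}$ is a barrier and $u^\sharp$ is bounded. Elliptic and parabolic Schauder estimates now show that the linearization is an isomorphism, and the implicit function theorem applies.
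\end{proof}

We attach the ends of Proposition \ref{prop:end} by requiring that the two radial functions agree at $z_0$ and at $z_0+1$. They then agree in between, as the Dirichlet problem on this strip has only one small solution. First replace each $r$ by $r^0+ar^1+a^2r^2$. This gives a holomorphic system, with parameter $\ell$, for $\xi=(p,q,O)$ and $a=(a_j)$. The surface $\Sigma$ is a solution with $\ell=0$ and $a=0$.

The linearization of this system in $(\xi,a)$ is Fredholm of index zero. Indeed, the equations for $p$ and $q$ are compact perturbations of the identity, by interior regularity, and the three low modes at $z_0$ balance the three unknowns $(O_j,a_j)$. An element of the kernel defines a function $w$ of polynomial growth to which \eqref{eq:inj} applies, so $w=0$. The quadratic and linear growth of $w$ detect the variations of $a_j$ and $O_j$, so the kernel is trivial. Hence the system has a holomorphic solution $\xi(\ell),a(\ell)$ near $\ell=0$, which is real for real $\ell$. By \eqref{eq:inj}, $J_j$ is the linearized solution with data $\ell(J_j)$, so $da(0)$ is surjective. We may thus use real analytic coordinates $(a,b)$ for $\ell$.

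Let $\mathcal D$ be the set of $(\ell,Z)$, with $Z=(Z_j)$, for which $\ell$ is small, the $|Z_j|$ are large and within a factor $2$ of each other, and
\[
|\arg Z_j|<\tfrac1{200},\quad|a_jZ_j^2|<3,\quad|T(a_j,Z_j)|>\Lambda_2,\quad|\arg T(a_j,Z_j)|<0.58\pi .
\]
Here $a_j=a_j(\ell)$ and $\Lambda_2$ is large.

\begin{prop}\label{prop:red}
For $(\ell,Z)\in\mathcal D$ there is a complex surface $S(\ell,Z)$ that solves \eqref{eq:core} and whose cylindrical ends are those of Proposition \ref{prop:end}. Its parameters and openings differ from $\xi(\ell)$ and $a(\ell)$ by $O(|Z|^{-4.5})$. Its Gaussian area $F(\ell,Z)$ is holomorphic. With $R_j=R(Z_j)$,
\begin{align}
\nabla_\ell F&=\cC+O\big(\max\nolimits_i|e^{-Z_i^2/4}|\big),\label{eq:dl}\\
\partial_{Z_j}F&=(2\pi+o(1))R_je^{-(Z_j^2+R_j^2)/4}+O\big(\max\nolimits_{i\ne j}|e^{-Z_i^2/4}|\big),\label{eq:dZ}
\end{align}
where $o(1)\to0$ uniformly as $|Z|\to\infty$. If $\ell$ and $Z$ are real, then so is $S(\ell,Z)$.
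\end{prop}
\begin{proof}
By \eqref{eq:T} and Rouch\'e's theorem, each opening within $|Z|^{-4}$ of $a_j(\ell)$ comes from a unique admissible $\alpha$ with $|y_0-T|\le|T|/100$. On the ball of radius $|Z|^{-4}$ about $(\xi(\ell),a(\ell))$, the true matching system is therefore a holomorphic $O(|Z|^{-4.5})$ perturbation of the system above. Cauchy's estimate and the contraction principle give a unique solution. Written in terms of $\alpha$, the system is holomorphic in $Z$ too, and so is its solution. Reality follows from uniqueness.

The first variation formula is an algebraic identity followed by an integration by parts, so it holds for complex surfaces. As $r_z=0$ at $Z_j$, it gives
\[
dF=\cC\cdot d\ell+\sum_j\int_0^{2\pi}\big(dZ_j+O(|r|\,|dO_j|)\big)e^{-(Z_j^2+r^2)/4}\sqrt{r^2+r_\theta^2}\,d\theta .
\]
The construction works on a slightly larger set than $\mathcal D$. So Cauchy's estimates give $\partial_\ell O=O(1)$ and $\partial_ZO=O(|Z|^{-3.5})$. As $R_j=O(1)$, and $v,v_\theta=o(1)$ at $Z_j$, the formulas follow.
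\end{proof}

When all $Z_j$ equal one real number $Z$, the function $F$ is holomorphic on $\{|a|\le Z^{-2}\}$, with $b$ in a fixed ball, and $\partial_ZF=O(e^{-Z^2/4})$. By Cauchy's estimates, its Taylor coefficients in $a$ converge as $Z\to\infty$. Their limits define a real formal series $\hat F=\sum_\nu F_\nu(b)a^\nu$, with analytic coefficients and $\hat F(0)=\FF[\Sigma]$. Let $F^M$ be the sum over $|\nu|<M$. Integrating the same estimates in $Z$ bounds the $M$-th derivatives of $F$ uniformly on $\{|a|\le\frac12Z^{-2}\}$. On this set, therefore,
\begin{equation}\label{eq:taylor}
|F-F^M|\le C_M(|a|^M+e^{-Z^2/5}),\qquad|\nabla F-\nabla F^M|\le C_M(|a|^{M-1}+e^{-Z^2/5}).
\end{equation}

\section{A Rigidity Property of Cylindrical Ends}\label{sec:rigid}
We first show that a cylindrical end cannot be opened by a formal deformation.

\begin{prop}\label{prop:formal}
If $\hat\ell\in\Real[[s]]^d$ satisfies $\hat\ell(0)=0$ and $\nabla\hat F(\hat\ell)=0$, then $a(\hat\ell)=0$.
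\end{prop}
\begin{proof}
Suppose not. Write $a_j(\hat\ell)=\alpha_js^p+O(s^{p+1})$, where $p\ge1$ and the real numbers $\alpha_j$ are not all zero. Call an end \emph{dominant} if $|\alpha_j|$ is maximal, and set $\lambda=2|s|^{-p}/\max|\alpha_j|$. Let $\ell^*(s)$ be the Taylor polynomial of $\hat\ell$ of degree $2p+1$, and substitute
\[
\ell=\ell^*(s)+s^{2p+1}w,\qquad|w|\le1 .
\]
The curve $\hat\ell$ corresponds to a series $\hat w$ with $\hat w(0)=0$. For dominant ends, let $\zeta_j(s)=-2/a_j(\ell^*(s))$. Its Laurent series has real coefficients. Throughout, $s$ is small and complex, and $0<\eta<\eps\ll1$ are fixed.

\emph{Step 1: the heights.} Let $Z^0(s)$ be given by $Z_j^2=(1-\eps)\lambda$. Let $Z^1(s)$ be given by $Z_j^2=(1+\eps)\lambda$ on ends that are not dominant, and on dominant ends by
\[
Z_j^2=\big(1+\eps+20i\eps(1-\vartheta/\pi)\big)\lambda,\qquad\vartheta=\arg(-\alpha_js^p)\in[\eta,2\pi+\eta].
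\]
Thus $Z^1$ is smooth except on the rays $\vartheta=\eta$, which we call \emph{cuts}. Join $Z^0$ to $Z^1$ by changing first the imaginary and then the real part of $Z_j^2$. On a cut, join the two values of $Z_j^1$ by
\begin{equation}\label{eq:path}
Z_j^2=\zeta_j-4\log\zeta_j-4x .
\end{equation}
Here $x$ runs along a segment to $-i\Lambda_3$, along the right half of the circle $|x|=\Lambda_3$, and along a segment from $i\Lambda_3$. The constant $\Lambda_3$ is large. The endpoints are $x=-\frac\lambda4(\eps+i\eta\pm20i\eps+O(\eps^2))$, so $\re x\le C-c|x|$ along the path.

All of these heights lie in $\mathcal D$ and have $\re Z_j^2\ge(1-\eps)\lambda$. To see this, use
\[
T=\tfrac14Z_j^2\big(1-e^{i\vartheta}Z_j^2/\lambda\big)+o(\lambda)
\]
for a dominant end on the first paths, and
\begin{equation}\label{eq:Tx}
T=x+O\big((|x|+\log\lambda)^2/\lambda\big)+o(1)
\end{equation}
on \eqref{eq:path}. In both cases $|\arg T|<0.55\pi$. For the other ends, $|a_jZ_j^2|\le2-c$. We use only these heights below.

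The height $Z^0$ can be lowered within $\mathcal D$ to $|s|^{-p/4}$. So \eqref{eq:dZ} and \eqref{eq:taylor} show that $F$, as a function of $(s,w)$, has the asymptotic expansion $\hat F(s,w)$ as $s\to0$, uniformly in $w$ and $Z$. The same holds for its $w$-derivatives.

\emph{Step 2: replacing the curve.} We use a standard Jacobian argument; compare \cite{Tougeron}. Consider the algebra generated by $s$, $w$ and the $w$-derivatives of $\hat F$. Among its elements that vanish at $\hat w$, choose $f_1,\dots,f_h$ whose $w$-gradients at $\hat w$ are independent over $\Real((s))$, with $h$ maximal. We may assume that $\Delta=\det(\partial f_i/\partial w_k)_{i,k\le h}$ is nonzero at $\hat w$. In an $s$-adic neighborhood of $\hat w$, the set $\{f_1=\dots=f_h=0\}$ is a graph over the last $d-h$ coordinates.

The derivative of an element $f$ in a coordinate direction of this graph is $\pm\Delta^{-1}$ times a maximal minor of the Jacobian of $(f_1,\dots,f_h,f)$. If $f$ vanishes at $\hat w$, then so does this minor, by the choice of $h$. By induction, all derivatives of $f$ along the graph vanish at $\hat w$, so $f$ vanishes on the graph. In particular, $\nabla_w\hat F$ does. Let $\tilde w$ be the point of the graph whose last $d-h$ components are high order polynomial truncations of those of $\hat w$. Then $\nabla\hat F=0$ along $\tilde w$, and hence $\hat F=\FF[\Sigma]$ along $\tilde w$.

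Now form the $f_i$ from $F$ instead of $\hat F$, keeping the same polynomials in the last $d-h$ components. As $\Delta$ has finite order in $s$, Newton's method gives a solution $w(s,Z)$ of $f_1=\dots=f_h=0$. It is holomorphic, it is asymptotic to $\tilde w$, and $|\partial_Zw|\lesssim|s|^{-C}\max|e^{-Z_j^2/4}|$. Let $G(s,Z)$ and $G'(s,Z)$ be the values of $F-\FF[\Sigma]$ and $\nabla_wF$ at $w(s,Z)$. Both vanish to infinite order at $s=0$, and their $Z$-derivatives are $O(e^{-0.245\lambda})$.

\emph{Step 3: exponential smallness.} Let $f(s)$ be $G$ or $G'$ evaluated at $Z^0(s)$. Then $f$ is flat at $0$ and $\bar\partial f=O(e^{-0.24\lambda})$. The Cauchy-Pompeiu formula for $s^{-k}f$ on a fixed disc of radius $s_0$ gives, uniformly in $k$,
\[
|s^{-k}f(s)|\lesssim s_0^{-k}+\sup_{|s'|\le s_0}|s'|^{-k}e^{-0.24\lambda(s')}.
\]
Taking $k=\lceil0.24\,p\lambda(s)\rceil$ gives $f=O(e^{-0.23\lambda})$. Hence $G$ and $G'$ are $O(e^{-\lambda/5})$ at all our heights, and
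\begin{equation}\label{eq:dG}
\partial_ZG=\partial_ZF+G'\cdot\partial_Zw=\partial_ZF+O(e^{-2\lambda/5}).
\end{equation}
The function $G^1(s)=G(s,Z^1(s))$ is thus $O(e^{-\lambda/5})$. Away from the cuts, $\bar\partial G^1=O(e^{-(1+\eps/2)\lambda/4})$.

\emph{Step 4: the jump.} The ends that are cut along a given ray are the dominant ends with one given sign of $\alpha_j$. Move their heights along \eqref{eq:path}, one at a time. On this path
\[
e^{-Z_j^2/4}=\zeta_je^{-\zeta_j/4}e^x,\qquad R_j\,dZ_j=-4Z_j^{-2}\sqrt{2y_0}\,dx .
\]
By \eqref{eq:Tx} and Lemma \ref{lem:stokes}, $y_0\to\TT^{-1}(x)$ for fixed $x$ as $s\to0$. Also $|y_0|\lesssim|x|$. So \eqref{eq:dZ}, \eqref{eq:dG} and dominated convergence show that, up to a sign, the jump of $G^1$ is
\[
J=\sum_j(8\pi I+o(1))\,e^{-\zeta_j/4}+O(e^{-(1+\eps/2)\lambda/4}).
\]
Each difference $\zeta_i-\zeta_j$ either has a pole or tends to a \emph{real} constant. For all but finitely many $\eta$, its real part tends to $\pm\infty$ along the cut in the first case. Fix such an $\eta$ and a cut $\gamma_0$. Label the ends so that $\re\zeta_1$ is asymptotically smallest on $\gamma_0$. Each ratio $e^{-(\zeta_j-\zeta_1)/4}$ then has a nonnegative limit. As $I\neq0$,
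\[
J=(C_*+o(1))\,e^{-\zeta_1/4}\ \text{ on }\gamma_0,\qquad C_*\ne0 .
\]

\emph{Step 5: the contradiction.} Choose a local holomorphic coordinate $\varsigma(s)$ with $\varsigma^{-p}=\zeta_1/4$ and $\arg\varsigma\to\eta/p$ on $\gamma_0$. The Mittag-Leffler function $E(x)=\sum_k x^k/\Gamma(1+k/p)$ equals $pe^{x^p}+O(1)$ for $|\arg x|\le\pi/(2p)$ and is bounded elsewhere \cite[\S18.1]{EMOT}. For small $\mu>0$, the form $G^1E(\mu/\varsigma)\,d(\varsigma^{-p})$ decays rapidly at $s=0$. Stokes' theorem on a cut disc expresses
\begin{equation}\label{eq:borel}
\int_{\gamma_0}J\,E(\mu/\varsigma)\,d(\varsigma^{-p})
\end{equation}
as a sum of three kinds of terms: an integral over the boundary circle, an area integral involving $\bar\partial G^1$, and integrals over the other cuts.

All these integrals converge and are analytic for $0<\mu<1$, so the identity holds on that whole interval. The three kinds of terms stay bounded as $\mu\to1$. For the area integral this follows from Step 3. The other cuts make an angle of at least $\pi/p$ with $\gamma_0$, so $E(\mu/\varsigma)$ is bounded on them. However, by Step 4, \eqref{eq:borel} equals $(\pm pC_*+o(1))/(1-\mu^p)$. This is a contradiction.
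\end{proof}

As a consequence, we obtain a gradient inequality.

\begin{cor}\label{cor:loj}
There are $K\ge1$ and $\theta\in(0,\frac12]$ so that, for small real $\ell$ and large real $Z$ with $|a|\le\frac12Z^{-2}$,
\[
|a|^K+\big|F(\ell,Z)-\FF[\Sigma]\big|^{1/(1+\theta)}\lesssim|\cC|+e^{-Z^2/8}.
\]
\end{cor}
\begin{proof}
The formal real Nullstellensatz \cite[Corollary 4.8]{AS} states the following. If $f\in\Real[[\ell]]$ vanishes on every real formal curve through $0$ on which an ideal vanishes, then $f^{2n}$ plus a sum of squares lies in the ideal, for some $n$. Apply this to $f=|a|^2$ and the ideal generated by $\nabla\hat F$. It follows that $\ord\nabla\hat F\le4n\ord a$ along every real curve through $0$ on which $a\ne0$.

Let $K=4n+1$ and $M=2K+2$. The same inequality of orders then holds for $\nabla F^M$. By the curve selection lemma, $|a|^K\le|\nabla F^M|$ near $0$. The \L ojasiewicz inequality \cite{Loj} for the analytic function $F^M$ gives $|F^M-\FF[\Sigma]|\lesssim|\nabla F^M|^{1+\theta}$. Now use \eqref{eq:dl} and \eqref{eq:taylor}, absorbing the term $|a|^{M-1}$. (If there are no cylindrical ends, $F=F^M$ and only the \L ojasiewicz inequality is needed.)
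\end{proof}

\section{Uniqueness}\label{sec:flow}
Theorem \ref{thm:general} will follow from a stability statement.

\begin{prop}\label{prop:unique}
Let $\Sigma$ have standard ends. Given $C_0$ and $\eta>0$, there is a $\delta>0$ with the following property. Let $N_s$, $0\le s<s_1\le\infty$, be a rescaled unit-regular integral Brakke flow with area ratios at most $C_0$. If
\[
d_V(N_0,[\Sigma])\le\delta\quad\text{and}\quad\big|\FF[N_s]-\FF[\Sigma]\big|\le\delta\ \text{ for all }s,
\]
then $d_V(N_s,[\Sigma])\le\eta$ for all $s$.
\end{prop}

We compare the flow with the real surfaces $S=S(\ell,10\rho)$ inside $B_{5\rho}$. Call $(\ell,\rho)$ \emph{small} if $|\ell|$, $|a(\ell)|\rho^2$ and $1/\rho$ are sufficiently small. In this paragraph and the next two lemmas, $o(1)$ refers to these three quantities tending to zero.

Each end of $S$ lies within $o(|\xX|)$ of the corresponding end of $\Sigma$. As the links and directions are disjoint, $S$ is embedded with a uniform tubular neighborhood. Parabolic regularity for $\sqrt{-t}\,S$ bounds all derivatives of its curvature. Its pointed limits are $\Sigma$, planes and cylinders of radius $\sqrt2$. Also, $\phi_S=\sum\cC_i\tilde\psi_i$, where $\cC=o(1)$ and the $\tilde\psi_i$ converge smoothly to $-\psi_i$.

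We say that a measure $N$ is \emph{$\eta$-close to $S$ in $C^k(B)$} if, in the ball $B$, it is the multiplicity one normal graph over $S$ of a function with $C^k$ norm at most $\eta$. In that case $N$ is a graph $u$ over $\Sigma$ near the supports of the $\psi_i$, and we set $\ell(N)=\ell(u)$.

\begin{lem}\label{lem:extend}
Given $\eta_1>0$, there is an $\eta_0>0$ so that the following holds for small $(\ell,\rho)$. If $N_s$ is regular and $\eta_0$-close to $S$ in $C^2(B_{0.99\rho})$, then $N_{s'}$ is regular and $\eta_1$-close to $S$ in $C^3(B_{1.58\rho})$, for $s+1\le s'\le s+3$ and $s'+1<s_1$.
\end{lem}
\begin{proof}
Suppose not, and take counterexamples in which $\eta_0$ and the three small quantities tend to zero. Undo the rescaling, so that $s$ becomes time $-1$, and translate the point of failure to the origin. As $1.58e^{-1/2}<0.99$, the hypothesis holds on balls about the origin whose radii tend to infinity. The translates of $\sqrt{-t}\,S$ subconverge smoothly to a translate of $\sqrt{-t}\,\Sigma$, a shrinking cylinder, a plane or the empty flow.

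The translated Brakke flows subconverge to a flow with the same initial surface. By pseudolocality \cite[Theorem 1.5 and Remark 1.6]{INS}, this limit is smooth with bounded curvature for a short time. By uniqueness of such flows \cite{CY} and repetition of this argument, the two limits agree on the whole time interval. The convergence is then smooth, a contradiction.
\end{proof}

\begin{lem}\label{lem:improve}
There is an $\eta_1>0$ so that the following holds for small $(\ell,\rho)$, with $\eps=e^{-\rho^2/8}$. Suppose that $N$ has area ratios at most $C_0$, is $\eta_1$-close to $S$ in $C^3(B_{1.5\rho})$, and satisfies $\ell(N)=\ell$ and $\int\phi^2\Phi\,dN\le2\eps^2$. Then
\[
|a(\ell)|^K\lesssim\eps,\qquad\big|\FF[N]-\FF[\Sigma]\big|\lesssim\eps^{1+\theta},
\]
and $N$ is $o(1)$-close to $S$ in $C^2(B_{0.99\rho})$.
\end{lem}
\begin{proof}
For $w$ supported in $S\cap B_{2\rho}$ and $\cC'\in\Real^d$, we claim that
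\begin{equation}\label{eq:apriori}
\|w\|_{H^2}+\||\xX|\nabla w\|+|\cC'|\lesssim\Big\|L_Sw+\sum\cC_i'\tilde\psi_i\Big\|+\sum\Big|\int w\tilde\psi_i\Phi\Big| .
\end{equation}
Otherwise, \eqref{eq:gauss} and Rellich's theorem give a nonzero limit $(w,\cC')$ on $\Sigma$ for which the right side vanishes. This contradicts \eqref{eq:inj}.

Let $N$ be the graph of $v$. As $\xX\cdot\nN$ is bounded on $S$, the Gaussian measures of $N$ and $S$ are comparable, and
\[
\phi_N=\sum\cC_i\tilde\psi_i+L_Sv+O(\eta_1)\big(|v|+(1+|\xX|)|\nabla v|+|\nabla^2v|\big).
\]
Let $w=\chi v$, where $\chi$ cuts off between $B_{1.3\rho}$ and $B_{1.4\rho}$. The cutoff errors have norm $O(\rho^Ce^{-(1.3\rho)^2/8})=o(\eps)$. As $\ell(N)=\ell$, the last term of \eqref{eq:apriori} is at most $(C\eta_1+o(1))\|w\|_{H^1}$. Hence, for small $\eta_1$,
\[
\|w\|_{H^2}+|\cC|\lesssim\eps .
\]
Taylor expansion of the Gaussian area, with the area bounds for the tails, gives $|\FF[N]-F(\ell,10\rho)|\lesssim|\cC|\,\|w\|+\|w\|_{H^1}^2+\eps^2\lesssim\eps^2$. Corollary \ref{cor:loj} now gives the two inequalities. Finally, on unit balls centered in $B_{0.99\rho}$, the unweighted $L^2$ norm of $v$ is $O(\eps e^{(0.99\rho+1)^2/8})=o(1)$. Interpolation with the $C^3$ bound gives the last claim.
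\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
We may assume that $\eta$ is small. We choose $\eps_0$ small depending on $\eta$, and then $\delta\ll\eps_0^2$. For $k\ge1$ with $2k+1<s_1$, set
\[
e_k=\FF[N_{2k-2}]-\FF[N_{2k}],\qquad\eps_k^2=e_k+\tfrac14\eps_{k-1}^2,\qquad e^{-\rho_k^2/8}=\eps_k .
\]
Then $\frac12\eps_{k-1}\le\eps_k\le\eps_0$, so $\rho_k^2\le\rho_{k-1}^2+8\log2$. By \eqref{eq:mono}, there is a time $t_k\in[2k-1,2k]$ with $\int\phi^2\Phi\,dN_{t_k}\le2\eps_k^2$, and the flow moves by at most $C\eps_k$ in $d_V$ during $[2k-2,2k]$.

We claim that Lemma \ref{lem:improve} applies to $N_{t_k}$, with $\rho=\rho_k$ and $\ell=\ell_k:=\ell(N_{t_k})$, for as long as $d_V(N_s,[\Sigma])\le\eta$ on $[0,2k]$.

First note how two models compare. Suppose that $(\ell,\rho)$ and $(\ell',\rho')$ are small, $\rho'\le1.01\rho$, and $|\ell-\ell'|\rho'=o(1)$. Then the two models are $o(1)$-close in every $C^m(B_{1.55\rho'})$. Indeed, their parameters $\xi$ differ by $o(1/\rho')$, by Proposition \ref{prop:red}. This settles the compact part, the conical ends and the axes. On the cylindrical ends, both radial functions are uniformly $o(1)$-close to that of $\Sigma$, by Proposition \ref{prop:end} and \eqref{eq:ode}. For the same reasons, the model is $o(1)$-close to $\Sigma$ in $B_{1.55\rho}$ if $|\ell|\rho=o(1)$.

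Consider $k=1$. As $\delta\to0$, the flows converge to a flow with constant $\FF$, namely the static flow $\Sigma$. The convergence is smooth and $\rho_1$ stays bounded, so the claim holds.

Suppose that the claim holds for $k$. Apply Lemmas \ref{lem:improve} and \ref{lem:extend}, the latter with $\eta_1/2$. They show that $N_{t_{k+1}}$ is $\frac12\eta_1$-close to $S(\ell_k,10\rho_k)$ in $C^3(B_{1.58\rho_k})$. For two such graphs, testing $d_V$ with a cutoff times the squared distance to one of them gives $|\ell(N)-\ell(N')|\lesssim d_V(N,N')^{1/2}$. Hence
\[
|\ell_{k+1}|\lesssim\eta^{1/2},\qquad|\ell_{k+1}-\ell_k|\lesssim\eps_{k+1}^{1/2},\qquad|a(\ell_{k+1})|\lesssim\eps_{k+1}^{1/K}+\eps_{k+1}^{1/2}.
\]
So $(\ell_{k+1},\rho_{k+1})$ is small, and the comparison of models proves the claim for $k+1$. The constants do not grow with $k$, since Lemma \ref{lem:improve} restores the bound on $a$ at each step.

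Now let $D_k=\FF[N_{2k}]-\FF[\Sigma]+\frac13\eps_k^2$. Lemma \ref{lem:improve}, the bound $|\FF[N_{2k}]-\FF[N_{t_k}]|\le e_k$ and the definition of $\eps_k$ give
\begin{equation}\label{eq:lyap}
|D_k|\lesssim\eps_k^{1+\theta},\qquad D_{k-1}-D_k=\tfrac23\eps_k^2+\tfrac1{12}\eps_{k-1}^2 .
\end{equation}
Let $\Theta(x)=\operatorname{sgn}(x)|x|^{\theta/(1+\theta)}$. Between $D_k$ and $D_{k-1}$ we have $\Theta'\ge c/(\eps_k+\eps_{k-1})$, whatever their signs. Therefore
\begin{equation}\label{eq:length}
\eps_k\lesssim\Theta(D_{k-1})-\Theta(D_k).
\end{equation}
Summing, $\sum_k\eps_k\lesssim\eps_0^\theta$. So the flow moves by at most $C\eps_0^\theta$ in total, and by at most $C\sqrt\delta$ during any further time interval of length $4$. If $\eps_0$ is small, the flow thus stays within $\eta/2$ of $[\Sigma]$, and the induction never stops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
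In the first case, $\FF[N_s]$ decreases to $\FF[\Sigma]$ and $N_{s_i}\to[\Sigma]$ for some $s_i\to\infty$. Proposition \ref{prop:unique}, started at $s_i$, shows that $N_s\to[\Sigma]$. The convergence is smooth by unit-regularity. Here $D_k\ge0$, so \eqref{eq:lyap} gives $D_{k-1}-D_k\ge cD_{k-1}^{2/(1+\theta)}$. Hence $D_k\lesssim k^{-(1+\theta)/(1-\theta)}$. Summing \eqref{eq:length} from $k$ to infinity gives the rate, with $\beta=\theta/(1-\theta)$.

In the second case, $\FF[N_s]\to\FF[\Sigma]$ as $s\to-\infty$ and $N_{s_i}\to[\Sigma]$ for some $s_i\to-\infty$. Given $\eta$, choose $s_*$ so that $|\FF[N_s]-\FF[\Sigma]|\le\delta$ for $s\le s_*$. Apply Proposition \ref{prop:unique} on $[s_i,s_*)$ and let $i\to\infty$. This gives $d_V(N_s,[\Sigma])\le\eta$ for all $s<s_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
For large $i$, the proof of Proposition \ref{prop:unique} applies to the static flow $N_s=[\Sigma_i]$. Now $e_k=0$, so $\eps_k\to0$ and $\rho_k\to\infty$. By Lemma \ref{lem:improve}, $\FF[\Sigma_i]=\FF[\Sigma]$, and $\Sigma_i$ is $C^2$-close to $S(\ell_k,10\rho_k)$ in $B_{0.99\rho_k}$ for every $k$. If $\Sigma$ has a cylindrical end, then the curvature of $\Sigma_i$ does not decay at infinity.
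\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M. Aschenbrenner and A. Srhir, \emph{Analytic Nullstellens\"atze and the model theory of valued fields}, Math. Nachr. 297 (2024).
\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{BW} J. Bernstein and L. Wang, \emph{A remark on a uniqueness property of high multiplicity tangent flows in dimension 3}, Int. Math. Res. Not. (2015).
\bibitem{Brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.
\bibitem{CY} B.-L. Chen and L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. 15 (2007).
\bibitem{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).
\bibitem{CIM} T. H. Colding, T. Ilmanen and W. P. Minicozzi II, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).
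\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).
\bibitem{EMOT} A. Erd\'elyi, W. Magnus, F. Oberhettinger and F. Tricomi, \emph{Higher transcendental functions}, Vol. III, McGraw-Hill, 1955.
\bibitem{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{I} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.
\bibitem{INS} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).
\bibitem{Loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES notes, 1965.
\bibitem{OA} OpenAI, \emph{Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow}, preprint (September 2026), github.com/openai/math.
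\bibitem{Schulze} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014).
\bibitem{SW} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).
\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Tougeron} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\bibitem{Wang} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.
\bibitem{White} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\end{thebibliography}
\end{document}
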